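\documentclass[11pt,leqno]{article}
\usepackage{a4wide,amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\Fb}{\overline{\mathbb{F}}_{\mathfrak{p}}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Ad}{\mathrm{Ad}}
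\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Tate}{\mathrm{Tate}}
\newcommand{\Endproof}{\hfill$\square$\par\medskip}

\begin{document}

\title{The Andr\'e-Oort conjecture for ordinary CM cycles\\ on products of Drinfeld modular schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\paragraph{Abstract.}
Let $M$ be a product of Drinfeld modular schemes of arbitrary ranks over $\FF_q[T]$. Reducing the Galois orbit of a CM point at a prime of ordinary reduction gives a finite subset of $M$, which we call a CM cycle. We prove that the Zariski closure of any union of CM cycles, at one prime or at varying primes, is a finite union of special subschemes. We also show that a subscheme is special as soon as it contains a positive proportion of each cycle in a generic family. This gives, unconditionally, the ordinary case of the mod $\fp$ and arithmetic forms of the Andr\'e-Oort conjecture for these schemes.

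\section{Introduction}

The purpose of this paper is to prove an Andr\'e-Oort theorem for the integral models of Drinfeld modular varieties, and in particular for their fibres in special characteristic.

The classical conjecture says that a subvariety of a Shimura variety with a Zariski-dense set of special points is special. Breuer \cite{Br05} proved the analogue for products of Drinfeld modular curves in odd characteristic. He then formulated it in higher rank and proved it for curves \cite{Br12}. Hubschmid \cite{Hu} proved it for subvarieties of any dimension, for special points with separable reflex field. Recently Binyamini, Novikov and Saettone \cite{BNS1,BNS2} treated products of curves by point counting. All of these results concern generic characteristic.

Over the algebraic closure of a finite field every point has complex multiplication, so the question has to be asked for orbits instead of points. Edixhoven and Richard \cite{ER} proposed to use reductions of Galois orbits of CM points. Assuming the Generalized Riemann Hypothesis, they proved the resulting statement for a product of two classical modular curves. The arithmetic version, in which the prime varies too, was studied for the same surface by Richard \cite{Ri}. We treat both versions for Drinfeld modules, with any number of factors and any ranks.

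Let $q$ be any prime power, $A=\FF_q[T]$ and $k=\FF_q(T)$. Let $M_r$ be the affine space of relative dimension $r-1$ over $A$ that carries the Drinfeld module
\[
\phi_T=T+g_1\tau+\cdots+g_{r-1}\tau^{r-1}+\tau^r .
\]
Every Drinfeld module of rank $r$ over an algebraically closed $A$-field is isomorphic to at least one, and to only finitely many, of this monic form. Fix $r_1,\ldots,r_n$ and put
\[
M=M_{r_1}\times_A\cdots\times_A M_{r_n}.
\]
An integral closed subscheme of $M$ is \emph{special} if it is generically ordinary and as large as the endomorphisms and isogenies at its generic point allow. It may dominate $\mathrm{Spec}\,A$ or lie in one fibre. A \emph{CM cycle} is the reduction, at a place of ordinary reduction, of the Galois orbit of a CM point over its reflex field. It is a finite subset of $M(\Fb)$ for some prime $\fp$ of $A$, where $\FF_\fp=A/\fp$. Precise definitions are in \S\ref{SpecialSection} and \S\ref{CycleSection}.

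\begin{theorem}\label{AO}
The Zariski closure in $M$ of any union of CM cycles is a finite union of special subschemes.
\end{theorem}

In characteristic $\fp$, a subvariety through one point of a cycle has no reason to contain many of the others. It is therefore natural to ask how much of a cycle it can contain. Theorem \ref{AO} will be deduced from the following answer, which is uniform in $\fp$.

\begin{theorem}\label{Density}
Let $Z\subset M$ be closed.
\begin{enumerate}
\item For every $\beta>0$ there is a finite union $X\subset Z$ of special subschemes such that $|O\cap(Z\smallsetminus X)|\le\beta|O|$ for every CM cycle $O$.
\item If $n=1$, there are such an $X$ and a constant $C$ with $|O\cap(Z\smallsetminus X)|\le C|O|^{1-\delta}$ for every CM cycle $O$. Here $\delta>0$ depends only on $q$ and $r_1$.
\end{enumerate}
\end{theorem}

For example, let $r$ be prime and let $f\in A[g_1,\ldots,g_{r-1}]$ have coprime coefficients. The special subschemes in $\{f=0\}$ are then finite over $A$. So $f$ vanishes at only $O(|O|^{1-\delta})$ points of any CM cycle $O$, in any characteristic. Theorem \ref{AO} also contains the theorem of \cite{Br05} on dense sets of CM points and, for $A=\FF_q[T]$, that of \cite{Hu}; see Corollary \ref{Generic}. We do not treat non-ordinary reductions, and we do not determine $X$ effectively.

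Special characteristic brings a difficulty of its own. There are non-special subvarieties whose monodromy is smaller than their endomorphisms and isogenies predict \cite{P06b}. For $\fp=(T)$, one is the curve $\phi_T=g\tau+\tau^3$, along which $\phi_{T^2}$ commutes with $\FF_{q^2}$. Another is the curve $j_2=cj_1$ in rank two, with $1\ne c\in\FF_q^*$, along which the two modules differ by the automorphism $T\mapsto cT$ of $A$. So stability under a Hecke operator has to be used with some care.

The proof has a geometric part (\S\ref{Hecke}) and an arithmetic part (\S\ref{Cycles}). In the first we find a condition under which Hecke stability does produce a special factor. In the second we use the Riemann Hypothesis for ray class characters to find, inside any variety containing much of a cycle, a subvariety stable under many Hecke operators. Their eigenvalues at one prime can be prescribed to first order, and this excludes the phenomena above.

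Several ideas are borrowed. Intersecting a variety with its translate at a small split prime is Edixhoven's method \cite{Ed}. Raising the level at that prime to force unboundedness is due to Klingler and Yafaev \cite{KY} and is used in \cite{Hu}. The study of Hecke orbits through a cusp goes back to Chai \cite{Ch}, and their density in generic characteristic is in \cite{Br12}. Theorem \ref{Limit} is an algebraic counterpart of the use of unipotent flows by Clozel and Ullmo \cite{CU}. For monodromy we rely on the work of Pink \cite{P97,P98,P06a}.

\subsection{Drinfeld modules}

By a \emph{point} $z=(\phi_1,\ldots,\phi_n)$ of $M$ we mean a geometric point. We write $k_0$ for $k$ or $\FF_\fp$, according to the characteristic of $z$, and $\Omega_z$ for the algebraic closure of $k_0(z)$. Let $d(z)$ be the transcendence degree of $k_0(z)$ over $k_0$. Two points are \emph{conjugate} if they define the same point of the scheme $M$. Tate modules are always taken at primes not above the characteristic.

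We call a Drinfeld module $\phi$ \emph{ordinary} if it has generic characteristic or height one. A point is ordinary if all its coordinates are. We use the following facts, for which \cite{Dr,Go} are general references.

\paragraph{(F1)} If $\phi$ is ordinary of rank $r$, then $F=\End(\phi)\otimes k$ is a field with one place above $\infty$. Let $A_F$ be its ring of integers. Then $\phi$ is isogenous to a Drinfeld $A_F$-module of rank $s=r/[F:k]$, and these have $s-1$ moduli. The rational Tate module is $V_\ell(\phi)=\bigoplus_{\fl|\ell}V_\fl(\phi)$, where $V_\fl(\phi)$ has dimension $s$ over $F_\fl$. In characteristic $\fp$, the action on the formal module gives a \emph{canonical embedding} $F\subset k_\fp$, compatible with isogenies and with automorphisms of the base $A$-field. In particular $F/k$ is then separable. Over $\Fb$ one has $s=1$.

\paragraph{(F2)} Let $z'$ lie in the closure of $z$. A place of $\Omega_z$ taking $z$ to $z'$ embeds $\Hom(\phi_i,\phi_j)$ in $\Hom(\phi'_i,\phi'_j)$ and identifies the Tate modules. The Galois image for $z$ then contains an open subgroup of the Galois image for $z'$.

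\paragraph{(F3)} For a Drinfeld $A_F$-module over a finite field, the characteristic polynomial of Frobenius on $V_\fl$ has coefficients in $A_F$ and is independent of $\fl$. Its roots have one and the same absolute value at all infinite places of $\bar k$. Either all quotients of roots are roots of unity, or at every finite place some root is a unit. In the ordinary case, at each finite place at most one root is a non-unit, and at some place exactly one is.

\paragraph{(F4)} Over a finitely generated field, $\Hom(\phi,\psi)\otimes k_\ell$ is the space of Galois-equivariant maps $V_\ell(\phi)\to V_\ell(\psi)$ (Taguchi and Tamagawa; see \cite{Ta}).

\paragraph{(F5)} In the situation of (F1), the Galois image over any finitely generated field of definition of $\phi$ and its endomorphisms is Zariski-dense in $\GL(V_\fl(\phi))$ (Pink \cite{P97,P06a}). Here and below, linear groups of $V_\fl$ are taken over $F_\fl$.

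\subsection{Special subschemes}\label{SpecialSection}

Let $z$ be ordinary, and attach $F_i$ and $s_i$ to $\phi_i$ as in (F1). Isogeny divides $\{1,\ldots,n\}$ into \emph{classes} $I$, and $s_i=s_I$ depends only on the class. By (F1),
\begin{equation}\label{bound}
d(z)\le\sum_I(s_I-1).
\end{equation}

\begin{definition}{\em
The ordinary point $z$, and also its closure in $M$, is \emph{special} if equality holds in (\ref{bound}). A class $I$ is \emph{free} if $s_I\ge2$ and $z$ has transcendence degree $s_I-1$ over the field generated over $k_0$ by the coordinates outside $I$.
}\end{definition}

In generic characteristic this is the usual notion of a special subvariety. In characteristic $\fp$ it includes graphs of powers of the $|\fp|$-Frobenius, since these are isogenies. The scheme $M$ is special. If $z$ is special, every class with $s_I\geq 2$ is free. If $I$ is free, then $z$ is special if and only if the point obtained by deleting $I$ is special.

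\subsection{CM cycles}\label{CycleSection}

Let $V(z)$ be the restricted product over $\ell$ of the spaces $V_\ell(z)=\bigoplus_iV_\ell(\phi_i)$, and let $L_z\subset V(z)$ be the product of the Tate modules. All lattices in $V(z)$ will be direct sums over $i$.

The quotient of a monic module $\phi$ by a finite torsion submodule $P$, formed with the isogeny $\prod_{x\in P}(X-x)$, is again monic. Moreover $\phi/\phi[a]=\phi$ for monic $a\in A$ prime to the characteristic. Hence every lattice $L\subset V(z)$ defines a point $z[L]$ of $M$, together with an identification $V(z[L])=V(z)$ under which $L_{z[L]}=L$. The coordinates of $z[L]$ are integral over the $A$-algebra generated by those of $z$, and the construction commutes with specialization.

Now let $y\in M(\Fb)$ be ordinary. Put $R_i=\End(y_i)$, embed $K_i=R_i\otimes k$ canonically in $k_\fp$, and let $K=K_1\cdots K_n$. Let $\ff\in A$ be the product of the indices of the $R_i$ in their maximal orders. Let $J_K$ be the group of ideles of $K$ with component $1$ above $\fp\ff\infty$. For $b\in J_K$ the tuple $\Nm(b)=(N_{K/K_i}b)_i$ acts on $V(y)$, and we put
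\[
y_b=y[\Nm(b)^{-1}L_y].
\]

\begin{definition}{\em
The \emph{CM cycle} of $y$ is $O(y)=\{y_b \mid b\in J_K\}$.
}\end{definition}

This set is finite (\S\ref{ClassSection}), and $J_K$ acts transitively on it. Our proofs use only this definition. It agrees with the earlier description by the theory of complex multiplication \cite{Ha}, as follows. Let $x\in M(\bar k)$ be a CM point with separable CM fields $K_i\subset\bar k$, let $K$ be their compositum, and define $x_b$ in the same way. Let $b$ be a uniformizer at a prime $\fL$ of residue degree one over $k$. For almost all $\fL$ the isogeny $x\to x_b$ reduces to $\tau^{\deg\fL}$, so Frobenius at $\fL$ sends $x$ to $x_b$. By \v{C}ebotarev, the $x_b$ form the Galois orbit of $x$ over $K$. At any place of $\bar k$ that embeds $K$ in $k_\fp$, the reduction $y$ of $x$ is ordinary, the embedding is the canonical one, and the orbit reduces onto $O(y)$.

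\section{Hecke operators}\label{Hecke}

\subsection{Hecke orbits}

Let $F$ be as in (F1) and let $\Omega$ be an algebraically closed $A_F$-field. Let $C_s$ be the $\Omega$-variety of all Drinfeld $A_F$-modules $A_F\to\Omega\{\tau\}$ of rank $s$. We do not identify isomorphic modules, so $\dim C_s=s$. The coefficients of the images of a set of generators of $A_F$ embed $C_s$ and $C_{s-1}$ as disjoint locally closed subsets of one affine space.

Fix a prime $\fl$ of $A_F$ other than the characteristic. An \emph{$\fl$-isogeny} is an isogeny whose kernel is killed by a power of $\fl$, possibly an isomorphism. The kernels of given type form a finite \'etale cover of $C_s$. So the closure of a set stable under $\fl$-isogenies is stable, and remains so over extensions of $\Omega$.

For $\psi\in C_{s-1}$ and a non-zero ideal $\fa\subset A_F$, put
\[
e(X)=X\prod_{0\ne a\in\fa}\Big(1-\frac{X}{\psi_a(u)}\Big),
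\]
and define the module $\Tate_\fa(\psi)$ by $\Tate_\fa(\psi)_a\circ e=e\circ\psi_a$. Its coefficients are power series in $1/u$ whose coefficients are regular functions of $\psi$, and at $1/u=0$ it reduces to $\psi$. Over a complete valued field these series converge for $|u|$ large, and give the rank $s$ quotient of $\psi$ by the lattice $\psi_\fa(u)=\{\psi_a(u)\mid a\in\fa\}$; see \cite[\S7, \S9]{Dr}.

\begin{proposition}\label{Orbit}
Let $Y\subset C_s$ be closed and stable under $\fl$-isogenies, and suppose that it contains an ordinary point. Then $\dim Y=s$. If $s\ge2$, then $Y$ contains a point $\Tate_\fa(\psi)$ over $\Omega_1((1/u))$, for some algebraically closed $\Omega_1\supset\Omega$.
\end{proposition}

\paragraph{Proof.}
We use induction on $s$, the case $s=1$ being clear. Let $s\ge2$ and let $\phi\in Y$ be ordinary. Suppose that the modules $\fl$-isogenous to $\phi$ fall into finitely many isomorphism classes. Then the abelian group $(\End(\phi)\otimes k)^*$ has finitely many orbits on the lattices in $V_\fl(\phi)$. A non-scalar matrix commuting with this group would then have a compact conjugacy class in $\GL_s(F_\fl)$, which is impossible.

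So the affine variety of monic modules in $Y$ contains a curve with ordinary generic point $\phi$. At a place at infinity of this curve, $\phi$ does not have potentially good reduction. Let $\Omega_1$ be the completed algebraic closure of the local field there. By Tate uniformization, $\phi$ is isomorphic to the quotient of a module of smaller rank by a non-zero lattice. Write this lattice as $\Lambda_1\oplus\Lambda_2$, with $\Lambda_2$ isomorphic to an ideal $\fa$, and divide by $\Lambda_1$ first. We obtain $\psi\in C_{s-1}(\Omega_1)$, and since $\psi(\Omega_1)$ is divisible, $\phi\cong\psi/\psi_\fa(u_0)$ for some $u_0$. The module $\psi$ is ordinary, as its formal module is isomorphic to that of $\phi$.

Let $a$ generate a power of $\fl$. Replacing $u_0$ by $\psi_{a^m}(u_0)$ changes the quotient by an $\fl$-isogeny, so we may take $|u_0|$ as large as we like. The same holds for replacing $u_0$ by $u_0+\xi$ with $\xi\in\psi[\fl^\infty]$. These $\xi$ form an infinite bounded set. Hence, if a polynomial $f$ vanishes on $Y$, the series $f(\Tate_\fa(\psi))$ has infinitely many zeros in a closed disc on which it converges. It is therefore zero. This proves the second assertion.

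Let $Y_1$ be the set of $\psi'\in C_{s-1}$ with $f(\Tate_\fa(\psi'))=0$ for all such $f$. It is closed, and it contains $\psi$. If $v:\psi'\to\psi''$ is an $\fl$-isogeny, then for $|u|$ large it induces an $\fl$-isogeny $\psi'/\psi'_\fa(u)\to\psi''/\psi''_\fa(v(u))$. So $Y_1$ is stable, and $\dim Y_1=s-1$ by induction. Setting $1/u=0$ shows that $Y_1\subset\overline Y\smallsetminus Y$. Thus $\dim Y\ge s$.
\Endproof

\begin{corollary}\label{toOrbit}
Let $\phi$ be an ordinary point of $M_r$, with $F,s$ as in (F1), and let $k'\supset k_0$ be a subfield of its field of definition. If $\phi[gL_\phi]$ is conjugate to $\phi$ over $k'$ for all $g\in\SL(V_\fl(\phi))$, then $\phi$ has transcendence degree $s-1$ over $k'$.
\end{corollary}

\paragraph{Proof.}
Let $d\le s-1$ be this transcendence degree, and let $\phi'\in C_s$ be isogenous to $\phi$. With $a$ as above, $a^\ZZ\SL_s(F_\fl)$ has finitely many orbits on lattices. So every module $\fl$-isogenous to $\phi'$ is linked to some $\phi[gL_\phi]$ by an isogeny of bounded degree. These modules therefore lie in a constructible subset of $C_s$ of dimension at most $d+1$. By Proposition \ref{Orbit}, $d+1\ge s$.
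\Endproof

\subsection{Stabilizers}

Let $z$ be an ordinary point of $M$. Suppose that $\sigma\in\Aut(\Omega_z/k_0)$ and $z^\sigma=z[L]$. Then
\[
g:\;V(z)\stackrel{\sigma}{\longrightarrow}V(z^\sigma)=V(z[L])=V(z)
\]
satisfies $gL_z=L$, and $z[gL']=z[L']^\sigma$ for every lattice $L'$. These maps $g$ form a group which normalizes each $F_i$. Let $\cG(z)$ be the subgroup of finite index that centralizes all the $F_i$. In characteristic $\fp$ it is the whole group, because the canonical embeddings are preserved.

For a finite set $\Sigma$ of primes of $A$, let $\cG_\Sigma(z)$ be the image in $\prod_{\ell\in\Sigma}\GL(V_\ell(z))$ of the elements of $\cG(z)$ that preserve $L_z$ outside $\Sigma$. Fix a finite extension $k_z$ of $k_0(z)$ over which the ring $R=\bigoplus_{i,j}\Hom(\phi_i,\phi_j)$ is defined. Let $\Gamma_\Sigma(z)\subset\cG_\Sigma(z)$ be the image of its absolute Galois group. Since $k_z\sigma(k_z)$ is finite over both $k_z$ and $\sigma(k_z)$, the group $\cG_\Sigma(z)$ commensurates $\Gamma_\Sigma(z)$.

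\begin{lemma}\label{Tits}
Let $E$ be a local field and $U\subset\SL_s(E)$ an open subgroup whose normalizer in $\PGL_s(E)$ is unbounded. Then $U=\SL_s(E)$.
\end{lemma}

\paragraph{Proof.}
By a theorem of Tits \cite{Pr}, a proper open subgroup of $\SL_s(E)$ is compact. It then spans a lattice in the matrix algebra, and its normalizer preserves this lattice.
\Endproof

\begin{lemma}\label{Finite}
Let $J$ be a free class of $z$, or let $z$ be special and $J=\{1,\ldots,n\}$. Let $\bC_J$ be the group of adelic linear automorphisms of $V(z)$ that commute with $R$ and are trivial on the coordinates outside $J$. Then $\cG(z)\cap\bC_J$ has finitely many orbits on the set of lattices $cL_z$, $c\in\bC_J$.
\end{lemma}

\paragraph{Proof.}
Let $\Omega'$ be the algebraic closure of the field generated over $k_0$ by the coordinates outside $J$. Put $R_J=\bigoplus_{i,j\in J}\Hom(\phi_i,\phi_j)$. Consider tuples $(\psi_i)_{i\in J}$ of monic modules with an action of $R_J$, in which $\Hom(\phi_i,\phi_j)$ acts by homomorphisms $\psi_i\to\psi_j$. Generators of $R_J$ act with bounded degree, so these tuples form a scheme of finite type over $\Omega'$. By (F1) its dimension is at most $\sum_{I\subset J}(s_I-1)$.

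Each $z[cL_z]$ defines a point of this scheme of exactly that transcendence degree, so it is a generic point. There are finitely many of those. If $c$ and $c'$ give the same one, the conjugating automorphism gives $g\in\cG(z)\cap\bC_J$ with $gcL_z=c'L_z$.
\Endproof

Let $I$ be a class, $i\in I$, and $\fl$ a prime of $F_i$. We regard $\SL(V_\fl(\phi_i))$ as acting on $V(z)$, through the isogenies on the coordinates in $I$, and trivially at all other primes and coordinates.

\begin{proposition}\label{Full}
Let $I$ be free, $i\in I$, and let $\fl$ lie above $\Sigma$. Then $\Gamma_\Sigma(z)$ contains an open subgroup of $\SL(V_\fl(\phi_i))$, and $\cG_\Sigma(z)$ contains all of it.
\end{proposition}

\paragraph{Proof.}
Work over the field $\Omega'$ of the previous proof, and let $\Gamma'\subset\Gamma_\Sigma(z)$ be the Galois image over $\Omega'k_z$. It is trivial outside $I$. Let $\phi'\in C_s$ be isogenous to $\phi_i$. As $I$ is free, the closure over $\Omega'$ of the $\fl$-isogeny class of $\phi'$ is a union of components of $C_s$, whose generic points are isogenous to $\phi'$. By Proposition \ref{Orbit}, one of them contains a point $\Tate_\fa(\psi)$. So $\Gamma'$ contains an open subgroup of the Galois image of that module.

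For $N$ prime to the characteristic, the polynomial $\psi_N(X)-u$ is totally ramified over $\Omega_1((1/u))$, so its Galois group is all of $\psi[N]$. It follows that $\Gamma'$ contains all sufficiently small transvections of $V_\fl$ that fix a certain hyperplane pointwise, with trivial components at the other primes.

By (F5), conjugation by $\Gamma_\Sigma(z)$ gives the same for $s$ independent hyperplanes. In a suitable basis, $\Gamma_\Sigma(z)$ thus contains all elementary matrices close to $1$. These generate an open subgroup of $\SL(V_\fl)$.

By Lemma \ref{Finite}, $\cG_\Sigma(z)\cap\SL(V_\fl)$ is normalized by a group with unbounded image in $\PGL(V_\fl)$. Now apply Lemma \ref{Tits}.
\Endproof

\subsection{Varieties stabilized by Hecke operators}\label{BlockSection}

Consider the pairs $\alpha=(i,\fl)$ with $s_i\ge2$ and $\fl$ a prime of $F_i$ above $\Sigma$. Write $V_\alpha=V_\fl(\phi_i)$ and $F_\alpha=(F_i)_\fl$. By (F5), Pink's theorem on compact subgroups \cite[Main Theorem 0.2]{P98} applies to the image of $\Gamma_\Sigma(z)$ in $\prod_\alpha\PGL(V_\alpha)$. In type $A$ an isogeny of adjoint groups with non-zero derivative is an isomorphism, so the theorem reads as follows.

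There is a partition of the pairs $\alpha$ into \emph{blocks} $B$. For each block there are a local field $E_B$, an adjoint group $H_B$ over $E_B$, and for $\alpha\in B$ a continuous finite embedding and an isomorphism
\[
\iota_\alpha:E_B\to F_\alpha,\qquad H_B\otimes_{\iota_\alpha}F_\alpha\cong\PGL(V_\alpha),
\]
such that the image of $\Gamma_\Sigma(z)$ lies in $\prod_BH_B(E_B)$. There is a minimal such model, unique up to unique isomorphism, and we always use it. For this model, the closure of the commutator subgroup is the image of an open subgroup of $\prod_B\widetilde H_B(E_B)$, where $\widetilde H_B$ is the simply connected cover.

We embed $\widetilde H_B(E_B)$ in $\prod_{\alpha\in B}\SL(V_\alpha)$. Since $\SL\to\PGL$ has finite kernel, $\Gamma_\Sigma(z)$ itself contains an open subgroup of $\widetilde H_B(E_B)$.

\begin{lemma}\label{Block}
The image of $\cG_\Sigma(z)$ in $\prod_\alpha\PGL(V_\alpha)$ lies in $\prod_BH_B(E_B)$. If its image in $H_B(E_B)$ is unbounded and some $\iota_\alpha$ with $\alpha\in B$ is onto, then $\cG_\Sigma(z)\supset\widetilde H_B(E_B)$.
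\end{lemma}

\paragraph{Proof.}
By uniqueness, an element normalizing a compact Zariski-dense subgroup is rational for the minimal model of that subgroup. So a compact group has the same minimal model as its open normal subgroups, and commensurable groups have the same minimal model. Using uniqueness once more, the commensurator is rational for it. The second assertion follows from Lemma \ref{Tits}.
\Endproof

Call $B$ \emph{linear} if all $\alpha\in B$ lie above one prime $\ell$, with $F_\alpha=k_\ell$, and the maps $\iota_\alpha:E_B\to k_\ell$ are equal and onto. This is the condition that can fail in the examples of the introduction.

\begin{theorem}\label{Criterion}
Suppose that $z$ specializes to an ordinary closed point whose characteristic is not in $\Sigma$. Let $B$ be a linear block such that $\cG_\Sigma(z)$ has unbounded image in $H_B(E_B)$. Then $z$ has a free class.
\end{theorem}

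\paragraph{Proof.}
Let $\alpha,\alpha'\in B$, and let $\rho,\rho'$ be the representations of $\Gamma=\Gamma_\Sigma(z)$ on $V_\alpha,V_{\alpha'}$, of common dimension $s$. Their projectivizations differ by an isomorphism of algebraic groups over $k_\ell$. So, for some character $\chi:\Gamma\to k_\ell^*$, either $\rho'\cong\rho\otimes\chi$, or $s\ge3$ and $\rho'\cong\rho^\vee\otimes\chi$.

Take the Frobenius element of an ordinary closed point. By (F3), there is a finite place at which its eigenvalues under $\rho$ have valuations $(v,0,\ldots,0)$ with $v>0$. In the second case those under $\rho'$ would have valuations $(w-v,w,\ldots,w)$, which contradicts (F3). Hence $\rho'\cong\rho\otimes\chi$.

The elements of $\Gamma$ for which some quotient of eigenvalues under $\rho$ is not a root of unity form a non-empty open set, by (F5). Frobenius elements are dense in it. For such an element, (F3) shows that the value of $\chi$ is algebraic, is a unit at all finite places, and has the same absolute value at all infinite places. So it is a root of unity in $k_\ell$. Thus $\chi$ is trivial on an open subgroup.

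By (F4), the coordinates occurring in $B$ are isogenous. None occurs twice, because $F_i\otimes k_\ell$ is commutative. Let $(i,\fl)\in B$ and let $I$ be the class of $i$. By Lemma \ref{Block}, $\cG_\Sigma(z)$ contains $\widetilde H_B(E_B)$. This group acts on the $i$-th coordinate exactly as $\SL(V_\fl(\phi_i))$, and it acts trivially outside $I$. Now apply Corollary \ref{toOrbit}, with $k'$ generated by the coordinates outside $I$.
\Endproof

\subsection{Limits of free classes}

\begin{theorem}\label{Limit}
Let $Z\subset M$ be integral and closed, with generic point $z$, and suppose that its ordinary closed points are dense. If the points having a free class are dense in $Z$, then $z$ has a free class.
\end{theorem}

\paragraph{Proof.}
By (F1) and (F2) the fields $F_j$ of $z$ are separable over $k$. Fix a prime $\ell$, other than the characteristic of $z$, that splits completely in all of them, and put $\Sigma=\{\ell\}$. Let $(z_\nu)$ be a dense family of points of characteristic different from $\ell$, with free classes $I_\nu$. Identify $V_\ell(z_\nu)$ with $V_\ell(z)$ by (F2).

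By Proposition \ref{Full} there is an endomorphism $N_\nu$ of $V_\ell(z)$ with the following properties. It commutes with the $F_j$ and has square zero. It is non-zero on $V_\fl(\phi_j)$ for all $j\in I_\nu$ and $\fl|\ell$, and zero outside $I_\nu$. Finally,
\begin{equation}\label{unip}
1+xN_\nu\in\Gamma_\Sigma(z)\quad\mbox{for all sufficiently small }x\in k_\ell .
\end{equation}
Scale $N_\nu$ so that it preserves $L_z$ but is not divisible by $\ell$. After passing to a dense subfamily, there is one coordinate $i$ on which no $N_\nu$ is divisible by $\ell$.

\subparagraph{Step 1.} We show that $\cG_\Sigma(z)$ is unbounded in some $\PGL(V_\fl(\phi_i))$. Fix $m\ge1$. The lattices $(1+\ell^{-m}N_\nu)L_z$ lie between $\ell^mL_z$ and $\ell^{-m}L_z$, so they form a finite set $\mathcal L_m$. By Proposition \ref{Full}, for each $\nu$ there is $L\in\mathcal L_m$ with $z_\nu[L]\in Z$.

We claim that $z[L]\in Z$ for some $L\in\mathcal L_m$. Otherwise choose functions $f_L$ vanishing on $Z$ with $f_L(z[L])\ne0$. The product of the $f_L(z[L])$ is non-zero and integral over the coordinate ring of $Z$. The constant term of an integral equation of least degree for it is a non-zero function on $Z$ that vanishes at every $z_\nu$. This is a contradiction.

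Such a point $z[L]$ is generic in $Z$, hence conjugate to $z$. So for each $m$ there is an element $c_m=1+\ell^{-m}N_{\nu(m)}$ such that $c_mL_z=g_mL'_m$, where $g_m\in\cG_\Sigma(z)$ and $L'_m$ lies in a fixed finite set. Then $g_m^{-1}c_m$ stays in a compact set. The $c_m$ have determinant one and are unbounded on some $V_\fl(\phi_i)$, so the $g_m$ are unbounded in $\PGL(V_\fl(\phi_i))$. Let $B$ be the block of $(i,\fl)$.

\subparagraph{Step 2.} We show that $B$ is linear. Fix one $N=N_\nu$. It is non-zero on $V_\fl(\phi_i)$. By (\ref{unip}) it is then non-zero on $V_\alpha$ for all $\alpha\in B$, since $H_B(E_B)\to\PGL(V_\alpha)$ is injective. For small $x$, the operator $P(x)=\Ad(1+xN)-1$ on the Lie algebra of $H_B$ is defined over $E_B$. After base change by $\iota_\alpha$ it becomes
\[
X\longmapsto x[N,X]-x^2NXN .
\]
The two operators $X\mapsto[N,X]$ and $X\mapsto NXN$ are linearly independent on matrices modulo scalars. Indeed the second is non-zero, and a projector with the same kernel as $N$ is killed by the second but not by the first.

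Fix distinct small $x_1,x_2\ne0$. For small $x$ we then have $P(x)=\lambda_1P(x_1)+\lambda_2P(x_2)$ with unique $\lambda_1,\lambda_2\in E_B$, and
\[
\iota_\alpha(\lambda_1)=\frac{x(x-x_2)}{x_1(x_1-x_2)}\qquad\mbox{for every }\alpha\in B .
\]
The right side does not depend on $\alpha$, and it fills a neighbourhood of $0$ in $k_\ell$. So the $\iota_\alpha$ are onto and equal. Theorem \ref{Criterion} completes the proof.
\Endproof

\section{CM cycles}\label{Cycles}

In this section, implied constants and the exponents $c$ depend only on $q$ and the $r_i$, unless indicated. The value of $c$ may change from line to line. We put $D=\prod_ir_i!$.

\subsection{Estimating class numbers}\label{ClassSection}

Let $O=O(y)$, with $\fp,R_i,K_i,K,\ff$ as in \S\ref{CycleSection}. The degree over $k$ of the Galois closure of $K$ divides $D$.

Let $\ell\nmid\fp\ff$ be a prime that splits completely in $K$. Choose a basis of each $\ell$-adic Tate module of $y$ that diagonalizes $K_i\otimes k_\ell=k_\ell^{r_i}$. For $N$ prime to $\fp$, let $M(N)$ be the $\Fb$-variety of points of $M$ with a basis of the $N$-torsion of each coordinate. Applying $\Nm(b)^{-1}$ to our basis gives a basis for $y_b$, and so a point $\tilde y_b\in M(\ell)$.

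Let $U$ be the group of ideles of $K$ that are units congruent to $1$ modulo $\ff\ell$ at the finite places, and that lie in $T^\ZZ(1+\fm_v)$ at each infinite place $v$. Let $\cC$ be the quotient of the idele class group by $U$. It is finite, and $J_K\to\cC$ is onto.

\begin{lemma}\label{Ray}
The point $\tilde y_b$ depends only on the class of $b$ in $\cC$.
\end{lemma}

\paragraph{Proof.}
Suppose that $b'=\gamma bu$ with $b,b'\in J_K$, $\gamma\in K^*$ and $u\in U$. Then $\gamma_i=N_{K/K_i}\gamma$ is a unit at $\fp$, is congruent to $1$ modulo $\ff$, and is a power of $T$ times a $1$-unit at $\infty$. So $\gamma_i$ is an element of $R_i$ with leading coefficient $1$, divided by a monic element of $A$, and both can be taken prime to $\fp\ff$. Translating the lattice and the basis by $\gamma_i^{-1}$ therefore gives back the same point. The idele $u$ changes neither the lattice nor the basis modulo $\ell$.
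\Endproof

In particular $O$ is finite. Put $\lambda=2+\log|O|$.

\begin{lemma}\label{Size}
The genus of the Galois closure of $K$ and the degree of $\ff$ are both $\ll\lambda$.
\end{lemma}

\paragraph{Proof.}
If $y_b=y$, then $N_{K/K_i}b$ is trivial in $\Pic(R_i)$. By class field theory the norms have index at most $D$ in this group, so $|\Pic(R_i)|\le D|O|$. The class number of $K_i$ is $\gg q^{g(K_i)/2}$, by the bound of Stichtenoth given in \cite[\S3.1]{Br05}. Let $\ff_i$ be the index of $R_i$. Comparing the volumes of the local unit groups gives
\[
|\Pic(R_i)|\gg q^{g(K_i)/2}\,|\ff_i|\prod_{\mathfrak q|\ff_i}(1-|\mathfrak q|^{-1})^{r_i}\gg q^{g(K_i)/2}|\ff_i|^{1/2}.
\]
This bounds $g(K_i)$ and $\deg\ff$. Castelnuovo's inequality then bounds the genus of the Galois closure.
\Endproof

By the effective \v{C}ebotarev theorem we may, and from now on do, choose $\ell$ so that
\begin{equation}\label{ell}
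\deg\ell=2^eD\quad\mbox{with }2^e>2\max_ir_i,\qquad |\ell|\ll\lambda^c .
\end{equation}

\begin{lemma}\label{Mixing}
Let $\mathcal S\subset\cC$ have density $\mu>0$, and let $a$ be an idele supported above $\ell$. Then there is a prime $\fL'\nmid\fp\ff\ell\infty$ of $K$, with uniformizer $\pi$, such that
\begin{enumerate}
\item $\deg\fL'$ is an odd multiple of $D$, and $q^{\deg\fL'}\ll(\lambda/\mu)^c$;
\item the set of $b\in\mathcal S$ with $ba\pi\in\mathcal S$ has density at least $\mu^2/2$ in $\cC$.
\end{enumerate}
\end{lemma}

\paragraph{Proof.}
Let $m$ be an odd multiple of $D$. Let $f$ be the indicator function of $\mathcal S$, so that $\sum_\chi|\hat f(\chi)|^2=\mu$. Averaged over the primes $\fL'\nmid\fp\ff\ell\infty$ of degree $m$, the density in (2) is
\[
\sum_\chi|\hat f(\chi)|^2\,\chi(a)\,\mathrm{avg}\,\chi(\pi).
\]
A character that factors through the degree has order dividing $D$, because $U$ contains $T$ at an infinite place. For such a character $\chi(a\pi)=1$, so these terms contribute at least $\mu^2$.

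Every other character has conductor of degree $\ll\lambda$. By Lemma \ref{Size} and the Riemann Hypothesis for its $L$-function \cite[Ch.~9]{Ro}, we have $\mathrm{avg}\,\chi(\pi)\ll m\lambda q^{-m/2}$ once $q^m$ exceeds a suitable multiple of $\lambda^3$. This is at most $\mu/2$ for some $m$ satisfying (1).
\Endproof

\subsection{CM cycles on varieties}

\begin{theorem}\label{Produce}
There is $\delta>0$, depending only on $q$ and the $r_i$, with the following property. Let $Z\subset M$ be closed, let $O$ be a CM cycle with $|O|$ sufficiently large in terms of $Z$, and let $S\subset O\cap Z$ satisfy $|S|\ge|O|^{1-\delta}$. Then some point of $Z$ has a free class and specializes to a point of $S$.
\end{theorem}

\paragraph{Proof.}
We use the ideles $a$ of the following two types. Here $w$ runs through representatives of $(A/\ell)^*$, and all components not mentioned are $1$.
\begin{itemize}
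\item[(I)] The component at one prime $\fL|\ell$ of $K$ is $\ell w$.
\item[(II)] The components at two distinct primes above $\ell$ are $\ell^2$ and $\ell^3w$.
\end{itemize}

\subparagraph{Step 1.} We find a subvariety of $M(\ell)$ that is stable under a Hecke operator for each $a$.

For $W\subset M(\ell)$ irreducible and closed, let $\mathcal S_W$ be the set of $b\in\cC$ with $y_b\in S$ and $\tilde y_b\in W$. Let $\mu(W)$ be its density, and put
\[
Q(W)=\max\{\lambda,\ \deg W,\ 1/\mu(W)\}.
\]
Degrees in $M(N)$ are taken in the affine space whose coordinates are the coefficients of the modules and the basis vectors. This space has bounded dimension, and $M(N)$ is a union of components of a variety defined in it by equations of degree $\le|N|^c$. Put $\beta=|S|/|O|$. By B\'ezout's theorem, some component $W$ of the preimage of $Z$ in $M(\ell)$ has $Q(W)\ll_Z(\lambda/\beta)^c$.

Given $W$ and $a$, apply Lemma \ref{Mixing} to $\mathcal S_W$. Let $\ell'$ be the prime of $A$ below $\fL'$, and put $N=\ell^6\ell'^D$. Fix bases of the $\ell'$-adic Tate modules of $y$, transport them to each $y_b$ as we did at $\ell$, and let $t$ be the matrix of $\Nm(a\pi)$ at $\ell$ and $\ell'$. It is the same matrix for all $b$. Let $p:M(N)\to M(\ell)$ be the forgetful map. Let $h:M(N)\to M(\ell)$ be the map that applies $t^{-1}$ to the lattice and to its basis. Both maps are given by polynomials of degree $\ll|N|^c$, as one sees from the formula $\prod(X-x)$ for the isogeny. Consider the closed subset
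\[
W_a=p\big(p^{-1}(W)\cap h^{-1}(W)\big)\subset W .
\]
It contains $\tilde y_b$ whenever $b$ and $ba\pi$ lie in $\mathcal S_W$. By B\'ezout's theorem the degrees of its components add up to $\ll Q(W)^c$. So if $W_a\ne W$, it has a component $W'$ with $\dim W'<\dim W$ and $Q(W')\ll Q(W)^c$. We then replace $W$ by $W'$ and start again.

After at most $\sum r_i$ replacements, we have $W_a=W$ for every $a$, and still $Q(W)\ll_Z(\lambda/\beta)^c$. If $W$ is a point, then $Q(W)\ge|O|$. So if $\delta$ is small enough and $|O|$ is large, $\dim W\ge1$.

\subparagraph{Step 2.} Let $z\in Z$ be the image of the generic point of $W$. Choose a specialization of that generic point to some $\tilde y_b$ with $y_b\in S$. It shows that $z$ is ordinary and that $F_i\subset K_i$. Hence $\ell$ splits completely in $F_i$. It also gives a basis of $V_\ell(\phi_i)$ that lifts the level structure and is indexed by the primes of $K_i$ above $\ell$. The space $V_\fl(\phi_i)$ is spanned by the basis vectors of the primes above $\fl$.

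Let $\Sigma$ consist of $\ell$ and the finitely many primes $\ell'$ used for this $W$. Since $W_a=W$, the operator $h$ takes some lift of the generic point of $W$ to a point of $W$, which is again generic. So for each $a$ there is an element $g_a\in\cG_\Sigma(z)$, the inverse of the one defined by this conjugation, whose matrix at $\ell$ has the form
\[
\kappa\,\Nm(a)\,\kappa',\qquad \kappa\equiv\kappa'\equiv1\pmod\ell .
\]

We record its eigenvalues. Let $\mathrm{diag}(t_1,t_2,\ldots)$ be the matrix of $\Nm(a)$ on one coordinate, and suppose that the valuation of $t_1$ differs from those of the other $t_j$. Then $g_a$ has a simple eigenvalue in $t_1(1+\ell A_\ell)$, with an eigenvector congruent modulo $\ell$ to the first basis vector.

To see this, conjugate so that $\kappa=1$, and look for an eigenvector $v$ with $v_1=1$ and $v_j\in\ell A_\ell$ for $j>1$. Put $\xi=t_1(\kappa'v)_1$. The equations can be written as
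\[
v_j=t_j(\kappa'v)_j/\xi\qquad\mbox{or}\qquad v_j=\xi v_j/t_j-((\kappa'-1)v)_j ,
\]
according as $t_j$ has larger or smaller valuation than $t_1$. These formulas define a contraction, so they have a solution. The eigenvalue is simple because the principal minors of $\kappa'$ are units, so that $g_a$ has the same Newton polygon as $\Nm(a)$. As $g_a$ commutes with $F_i$, the eigenvector lies in the space $V_\fl(\phi_i)$ containing the first basis vector.

\subparagraph{Step 3.} We show that $\iota_\alpha$ is onto for every $\alpha=(i,\fl)$ above $\ell$. Choose two primes of $K_i$ above $\fl$, and an idele $a$ of type (II) supported above them. By Step 2, the eigenvalues of $g_a$ on $V_\alpha$ have valuations $2,3,0,\ldots,0$. So $\Ad(g_a)$ has exactly one eigenvalue of valuation $1$ in this factor, and it is congruent to $\ell w$ modulo $\ell^2$.

By Lemma \ref{Block}, the characteristic polynomial of $\Ad(g_a)$ has coefficients in the complete field $\iota_\alpha(E_B)$, where $B$ is the block of $\alpha$. This eigenvalue therefore lies in that field. As $w$ varies, we see that the field contains a uniformizer and meets every residue class. So it equals $k_\ell$.

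\subparagraph{Step 4.} Since $d(z)\ge1$, some $s_i$ is at least $2$. Fix a prime $\fL|\ell$ of $K$, let $\fl_j$ be the prime of $F_j$ below it, and let $B$ be the block of $(i,\fl_i)$. By Step 3, $E_B\cong k_\ell$.

No member of $B$ lies above a prime $\ell'$. Indeed, comparing residue fields would show that $\deg\ell$ divides $f\deg\fL'$ for some $f\le\max r_j$. This contradicts (\ref{ell}) and Lemma \ref{Mixing}(1).

Let $a$ be of type (I) at $\fL$. On each $V_\ell(\phi_j)$, the element $g_a$ has one eigenvalue in $\ell w(1+\ell A_\ell)$, occurring in $V_{\fl_j}(\phi_j)$. Reduction modulo $\ell$ shows that its other eigenvalues are $1$-units. So $g_a$ generates an unbounded subgroup of $H_B(E_B)$, and hence of $\PGL(V_\alpha)$ for every $\alpha\in B$. It follows that all members of $B$ have the form $(j,\fl_j)$.

Let $(j,\fl_j)\in B$ and consider the continuous automorphism $\sigma=\iota_{(j,\fl_j)}\circ\iota_{(i,\fl_i)}^{-1}$ of $k_\ell$. It carries the characteristic polynomial of $\Ad(g_a)$ in one factor to that in the other. In both factors, the roots of positive valuation are $\ell w$ times $1$-units. So $\sigma(\ell w)/\ell w$ is a $1$-unit for all $w$. Hence $\sigma$ is the identity on the residue field.

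\subparagraph{Step 5.} We show that $\sigma$ is the identity. By Lemma \ref{Block}, $\cG_\Sigma(z)$ contains $\widetilde H_B(E_B)$. By Corollary \ref{toOrbit}, $\phi_j$ has transcendence degree $s_j-1$. So Proposition \ref{Full} applies to the single module $\phi_j$.

Let $F'_j\subset F_j$ be the field generated by the values of $\theta(\gamma)=\tr(\gamma)\tr(\gamma^{-1})$, computed over $F_j$ on the $j$-th coordinate, at the Frobenius elements of the closed points of a model of $k_z$. It is infinite by (F5).

We claim that $F_j/F'_j$ is purely inseparable. If not, there are primes $\fm\ne\fm'$ of $F_j$, not above $\fp\infty$, with the same restriction to $F'_j$. By the density of Frobenius elements, the value of $\theta$ on $V_\fm(\phi_j)$ then determines its value on $V_{\fm'}(\phi_j)$, for every Galois element. But by Proposition \ref{Full} the Galois image contains an open subgroup of $\{1\}\times\SL(V_{\fm'})$, on which $\theta$ is not constant. This proves the claim.

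Since $k_\ell$ is separable over $F_j$, it follows that $F_j$ is the set of elements of $k_\ell$ that are purely inseparable over $F'_j$. The same holds for $i$. Now $\theta-1$ is the trace of $\Ad$, so $\sigma(F'_i)=F'_j$, and therefore $\sigma(F_i)=F_j$.

The functions $T$ and $\sigma(T)$ in $F_j$ have degrees at most $r_j$ and $r_i$. By Step 4 their difference vanishes at $\fl_j$, whose degree exceeds $r_i+r_j$ by (\ref{ell}). So $\sigma(T)=T$. As $\sigma$ fixes $\FF_q$ and is continuous, it is the identity.

Thus $B$ is linear, and $z$ has a free class by Theorem \ref{Criterion}.
\Endproof

\subsection{Proof of Theorem \ref{Density}}

Call an integral closed subscheme $Z\subset M$ \emph{rich} if there is $\beta>0$ such that every non-empty open subset of $Z$ contains at least $\beta|O|$ points of some CM cycle $O$. If $n=1$, we also call $Z$ rich if this holds with $|O|^{1-\delta}$ in place of $\beta|O|$.

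\begin{proposition}\label{Rich}
A rich subscheme is special.
\end{proposition}

\paragraph{Proof.}
Let $z$ be the generic point of a rich subscheme $Z$. The ordinary closed points are dense in $Z$, so $z$ is ordinary.

Suppose first that, for some bound $m$, the ordinary closed points $y\in Z$ with $|O(y)|\le m$ are dense. There are only finitely many separable extensions of $k$ of bounded degree and genus. So by Lemma \ref{Size}, the rings $\End(y_i)$ of these points fall into finitely many isomorphism classes of $A$-algebras. Having an endomorphism with a given irreducible minimal polynomial of degree $r_i$ is a constructible condition. Hence $s_i=1$ for all $i$, and $z$ is special.

Otherwise, by shrinking the open sets, we may take the cycles in the definition of richness as large as we like. By Theorem \ref{Produce}, every non-empty open subset of $Z$ contains a point with a free class. By Theorem \ref{Limit}, $z$ has a free class $I$. If $I=\{1,\ldots,n\}$, and in particular if $n=1$, we are done.

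If not, let $Z'$ be the closure of the projection of $Z$ to the coordinates outside $I$. A cycle $O(y)$ projects into a cycle $O(y')$, with fibres of equal size. Its image is an orbit of a group of norms, so it has at least $|O(y')|/D$ points. Hence $Z'$ is rich, with $\beta/D$ in place of $\beta$. By induction on $n$ it is special, and so is $Z$.
\Endproof

\paragraph{Proof of Theorem \ref{Density}.}
We use Noetherian induction on $Z$. Treating the components separately, we may assume that $Z$ is integral. If $Z$ is special, take $X=Z$. Otherwise $Z$ is not rich. So it has a non-empty open subset that contains at most $\beta|O|/2$ points of every cycle $O$, or at most $|O|^{1-\delta}$ points in case (2). Apply the induction hypothesis to the complement, with $\beta/2$ in case (1).
\Endproof

\subsection{Proof of Theorem \ref{AO}}

Theorem \ref{Density} accounts for most points of each cycle. To account for all of them, we need to know how a cycle is distributed among special subschemes. By a \emph{piece of index $m$} we mean an orbit, in a cycle $O$, of a subgroup of $J_K$ of index at most $m$. It has at least $|O|/m$ points. A non-empty intersection of pieces of indices $m$ and $m'$ is a piece of index $mm'$.

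\begin{proposition}\label{Pieces}
Let $X$ be special. There are an integer $m$ and finitely many special subschemes of the same dimension as $X$ with the following property. Every CM cycle meeting $X$ is a union of pieces of index $m$, each contained in one of these subschemes.
\end{proposition}

\paragraph{Proof.}
Let $z$ be the generic point of $X$, and let $\bC=\bC_{\{1,\ldots,n\}}$ as in Lemma \ref{Finite}. It is a product of adelic groups $\GL_{s_I}$, one for each class. Let $\det$ be the tuple of determinants.

By Proposition \ref{Full}, the orbit of $cL_z$ under $\cG(z)\cap\bC$ depends only on $\det c$. So the set of orbits is the quotient $\Delta$ of $\det\bC$ by the determinants of $\cG(z)\cap\bC$ and of the stabilizer of $L_z$. This is an abelian group, and it is finite by Lemma \ref{Finite}. The closure of $z[cL_z]$ depends only on the class of $c$ in $\Delta$. It is special and has the same dimension as $X$.

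Let $y\in X(\Fb)$ be ordinary, and specialize $z$ to $y$. The canonical embeddings are compatible with isogenies, so for $b\in J_K$ the element $\Nm(b)$ commutes with all homomorphisms between the coordinates of $y$. It therefore lies in $\bC$, where we give it the component $1$ at $\fp$ if $z$ has generic characteristic. The point $y_b$ is a specialization of $z[\Nm(b)^{-1}L_z]$. So the orbits of the kernel of $J_K\to\Delta$ are the required pieces, and $m=|\Delta|$.
\Endproof

\paragraph{Proof of Theorem \ref{AO}.}
We prove the following by induction on $\dim X$, for all $m$ at once. \emph{If $X$ is special, the closure $Z$ of any union of pieces of index $m$ contained in $X$ is a finite union of special subschemes.} The theorem is the case $X=M$, $m=1$.

We may assume that $Z\ne X$. Apply Theorem \ref{Density} to $Z$ with $\beta<1/m$. It gives special subschemes $X_1,\ldots,X_t\subset Z$ such that each of our pieces meets one of them. They have smaller dimension than $X$.

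By Proposition \ref{Pieces}, each of our pieces is now a union of pieces of bounded index, each contained in one of finitely many special subschemes of smaller dimension than $X$. Apply the induction hypothesis to each of these subschemes.
\Endproof

\begin{corollary}\label{Generic}
Let $Y\subset M_{\bar k}$ be an irreducible subvariety containing a Zariski-dense set of CM points whose CM fields are separable over $k$. Then the generic point of $Y$ is special.
\end{corollary}

\paragraph{Proof.}
For each of these CM points, infinitely many primes split completely in its reflex field. By \S\ref{CycleSection}, its closure in $M$ is therefore the closure of a union of CM cycles. The same then holds for the closure of the image of $Y$ in $M$, which is irreducible. Apply Theorem \ref{AO}.
\Endproof

\end{document}
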